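\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\pone}{\mathbb P^1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}[section]
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{maindefinition}[maintheorem]{Definition}
\newtheorem{definition}[theorem]{Definition}
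\numberwithin{equation}{subsection}

\begin{document}

\title[Character varieties of free groups]
{Exotic automorphisms of the character varieties of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
March\'e and Simon proved that the automorphism group of the
$\SL_2(\C)$-character variety of a closed surface of genus at least three is a
finite extension of the mapping class group. We show that the corresponding
statement is false for the free group of every rank $r\geq3$. Already among
automorphisms defined over $\Z$, the group $\Out(F_r)$ has infinite index.
The full automorphism group is countable but not finitely generated: all its
elements have algebraic integer coefficients, and the absolute Galois group of
$\Q$ acts faithfully on it. We also show that a complex number $\alpha$ is
algebraic if and only if some nontrivial automorphism fixes every character
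taking the value $\alpha$ on a given generator.
\end{abstract}

\maketitle

{\scriptsize\tableofcontents}

\section{Introduction and statement of results}

Let $F_r$ be the free group on $a_1,\ldots,a_r$. Its representations in
$\SL_n(\C)$ are parametrised by $R_{r,n}=\SL_n(\C)^r$, and its
\emph{character variety} $X_{r,n}$ is the categorical quotient of $R_{r,n}$ by
simultaneous conjugation. The ring $\C[X_{r,n}]$ is generated by finitely many
of the trace functions $t_w(\rho)=\tr\rho(w)$, $w\in F_r$ \cite{Procesi}.
We are mainly concerned with $X_r=X_{r,2}$ and its group $\Aut(X_r)$ of
algebraic automorphisms.

\begin{maindefinition}
An automorphism $\phi$ of $X_r$ is \emph{standard} if there are
$\psi\in\Aut(F_r)$ and a homomorphism $\epsilon\colon F_r\to\{\pm1\}$ such that
$\phi^*t_w=\epsilon(w)\,t_{\psi(w)}$ for all $w$. Otherwise it is
\emph{exotic}.
\end{maindefinition}

Standard automorphisms have a long history. They preserve the \emph{ring of
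Fricke characters} $\Phi_r$, generated over $\Z$ by the $t_w$.
Horowitz~\cite{Horowitz75} proved that $\Out(F_r)$ acts faithfully on $\Phi_r$
for $r\geq3$, and the action was studied further by Magnus~\cite{Magnus} and
Brown~\cite{Brown}. For the fundamental group of a closed orientable surface of
genus at least three, March\'e and Simon~\cite{MS} proved that mapping classes
and sign changes give all automorphisms of the character variety.

The two smallest free groups are exceptional: $X_1=\C$ and $X_2=\C^3$ have
continuous families of automorphisms. This leaves the following question,
which to our knowledge was open in every rank.

\medskip
\textbf{Basic question:}
\textit{For $r\geq3$, is every automorphism of $X_r$ standard? If not, does
$\Out(F_r)$ at least have finite index in $\Aut(X_r)$?}
\medskip

Both parts have a negative answer, even over the integers.

\begin{maintheorem}\label{thm:integer}
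For each $r\geq3$ there is an automorphism $\tau$ of $X_r$ such that
$\tau^*\Phi_r=\Phi_r$ and $\tau^k$ is exotic for every $k\neq0$.
In particular, $\Out(F_r)$ has infinite index in the automorphism group of the
ring of Fricke characters.
\end{maintheorem}

\begin{proof}[Overview of proof]
Section~\ref{sec:equivariant} attaches an automorphism to each
conjugation-equivariant morphism $\SL_2\times\SL_2\to\SL_2$, and shows that it
is standard only when the morphism is a word, up to sign. In
Section~\ref{subs:construction} we conjugate a word by a matrix that becomes
singular along a hypersurface. The word is trivial on that hypersurface, so no
poles appear. Section~\ref{subs:nonword} shows that no nonzero power of the
result is a word.
\end{proof}

Nevertheless, the continuous families seen in ranks one and two do not persist.
This part of our results holds for all $n$.

\begin{maintheorem}\label{thm:integral}
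Let $r,n\geq2$ with $(r,n)\neq(2,2)$, and let $\phi\in\Aut(X_{r,n})$. For every
$w\in F_r$, the function $\phi^*t_w$ on $R_{r,n}$ is a polynomial in the matrix
entries whose coefficients are algebraic integers. In particular,
$\Aut(X_{r,n})$ is countable.
\end{maintheorem}

\begin{proof}[Overview of proof]
The function field of $X_{r,n}$ carries a natural division algebra.
Section~\ref{subs:gauss} shows that it remains a division algebra after
completion at any Gauss norm. Section~\ref{subs:brauer} transfers this property
to its pullback by $\phi$. Elements of reduced norm one in such an algebra have
integral traces, and the theorem follows in Section~\ref{subs:traces}.
\end{proof}

The group $\Aut(\C)$ acts on $\Aut(X_r)$ by acting on coefficients. For
$r\geq3$, Theorem~\ref{thm:integral} shows that this action factors through
$\Gal(\Qbar/\Q)$. It fixes every standard automorphism. The next two theorems
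are reminiscent of Belyi's theorem~\cite{Belyi}.

\begin{maintheorem}\label{thm:belyi}
Let $r\geq3$ and $\alpha\in\C$. The hypersurface $\{t_{a_1}=\alpha\}$ is fixed
pointwise by some nontrivial automorphism of $X_r$ if and only if $\alpha$ is
algebraic.
\end{maintheorem}

\begin{maintheorem}\label{thm:galois}
For $r\geq3$, the action of $\Gal(\Qbar/\Q)$ on $\Aut(X_r)$ is faithful.
\end{maintheorem}

\begin{proof}[Overview of proofs]
If $\alpha=\zeta+\zeta^{-1}$ with $\zeta^m=1$ and $\zeta\neq\pm1$, then the
standard automorphism $a_3\mapsto a_1^ma_3$ fixes the hypersurface.
Section~\ref{subs:congruence} gives a rule for passing from values of $\alpha$
already obtained to new ones. Section~\ref{subs:saturated} contains an
elementary result on odd rational functions, which implies that the rule
reaches all algebraic numbers. The proofs are completed in
Section~\ref{subs:galois}.
\end{proof}

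\begin{maincorollary}
For $r\geq3$, the countable group $\Aut(X_r)$ is not finitely generated.
In particular, it is not abstractly commensurable with $\Out(F_r)$.
\end{maincorollary}

\begin{proof}
By Theorem~\ref{thm:integral}, a finitely generated subgroup is fixed pointwise
by an open subgroup of $\Gal(\Qbar/\Q)$. By Theorem~\ref{thm:galois}, it is
therefore a proper subgroup. On the other hand, $\Out(F_r)$ is finitely
generated.
\end{proof}

The earlier work closest to our constructions is that of Marshall and
Martin~\cite{MM} on two-generator Kleinian groups. They study the elements of
norm one in a quaternion algebra over a polynomial ring in two variables,
associated with words in $a_1$ and $a_2a_1a_2^{-1}$. They find individual
elements with irrational or non-real coefficients, which cannot come from
words, and they show that solutions with rational coefficients have
half-integer coefficients. Thus the existence of units other than words, and a
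first integrality statement for units, are due to them.

We do not determine generators for $\Aut(X_r)$. Our constructions are also
specific to $\SL_2$; for $n\geq3$ we prove only Theorem~\ref{thm:integral}.

\section{Context: generic matrices and a free Fuchsian group}

Section~\ref{subs:generic} collects the facts from invariant theory that we
need. Section~\ref{subs:pingpong} describes a pair of matrices on which we will
test whether a map is a word.

\subsection{The algebra of equivariant rational maps}\label{subs:generic}

Fix $r,n\geq2$, and write $\pi\colon R\to X$ for the surjective quotient map
$R_{r,n}\to X_{r,n}$. Throughout, \emph{invariant} and \emph{equivariant} refer
to conjugation. Put $K=\C(X)$ and $L=\C(R)$, and let $D\subset M_n(L)$ be the
algebra of equivariant rational maps from $R$ to $M_n(\C)$.

The ring $\C[R]$ is factorial, its units are the nonzero constants, and
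$\SL_n(\C)$ has no nontrivial characters. Hence every invariant hypersurface in
$R$ has an invariant equation. Applying this to polar divisors, we see that $K$
is the field of invariants in $L$, and that each element of $D$ is an
equivariant morphism divided by an element of $\C[X]$.

The reducible representations form a closed set
$R^{\rm red}=\pi^{-1}(X^{\rm red})$. Over $X\setminus X^{\rm red}$, the map $\pi$
is a principal $\PGL_n$-bundle in the \'etale topology, by Luna's slice
theorem~\cite{Luna}. The associated bundle of matrix algebras is an Azumaya
algebra $\mathcal D$ on $X\setminus X^{\rm red}$ with generic fibre $D$.
So $D$ is a central simple $K$-algebra, $D\otimes_KL=M_n(L)$, and the reduced
trace and norm of $D$ are the usual trace and determinant.

\begin{theorem}[Amitsur, Procesi; see {\cite[Chapter~14]{Saltman}}]
\label{thm:generic}
Let $\kappa$ be an algebraically closed field of any characteristic, and
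$N\geq2$. The equivariant rational maps from $M_n(\kappa)^N$ to $M_n(\kappa)$
form a division algebra.
\end{theorem}

\begin{lemma}\label{lem:division}
For $\kappa$ as above, the determinant of a nonzero equivariant morphism
$\SL_n(\kappa)^r\to M_n(\kappa)$ does not vanish identically.
In particular, $D$ is a division algebra.
\end{lemma}

\begin{proof}
Every diagonal matrix of determinant one is the commutator of a diagonal matrix
and a cyclic permutation matrix. So taking $r$ commutators gives a dominant
equivariant morphism $\GL_n(\kappa)^{2r}\to\SL_n(\kappa)^r$. Compose with this
morphism and apply Theorem~\ref{thm:generic}.
\end{proof}

\subsection{A pair of parabolic matrices}\label{subs:pingpong}

Let
\[
A_0=\begin{pmatrix}1&4\\0&1\end{pmatrix},\qquad
B_0=\begin{pmatrix}1&0\\4&1\end{pmatrix}
\]
act on $\pone$ by M\"obius transformations. For any matrix-valued function $g$
of two matrices $A,B$, we write $g_0=g(A_0,B_0)$. Put
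\[
\Omega_A=\{|z|\geq3\}\cup\{\infty\},\qquad \Omega_B=\{|z|\leq1/3\}.
\]
The following is the classical ping-pong argument.

\begin{lemma}\label{lem:pingpong}
Let $u$ be a nontrivial reduced word in $A,B$. Then $u_0(1)$ lies in $\Omega_A$
if $u$ begins with a power of $A$, and in $\Omega_B$ otherwise. In particular,
$u_0$ is not scalar. All fixed points of $u_0$ lie in $\Omega_A\cup\Omega_B$,
and each is the limit of $u_0^k(1)$ as $k\to+\infty$ or as $k\to-\infty$.
\end{lemma}

\begin{proof}
For $k\neq0$, the map $A_0^k(z)=z+4k$ sends $\{|z|\leq1\}$ into $\Omega_A$, and
$B_0^k(z)=1/(4k+1/z)$ sends $\{|z|\geq1\}\cup\{\infty\}$ into $\Omega_B$.
The first assertion follows by induction on the number of syllables. It shows
that $u_0$ has infinite order and does not fix $1$. As $u_0\in\SL_2(\Z)$, it is
hyperbolic or parabolic. Its fixed points are therefore the stated limits, and
these lie in the closed set $\Omega_A\cup\Omega_B$.
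\end{proof}

\section{Equivariant maps and a first example}\label{sec:equivariant}

In Sections~\ref{sec:equivariant} to~\ref{sec:galois}, the symbols $K$ and $D$
refer to the case of two $2\times2$ matrices. We regard these matrices $A,B$ as
elements of the quaternion algebra $D$, and put $x=\tr A$. Commutators are
$[g,h]=ghg^{-1}h^{-1}$. The adjugate $\bar g=(\tr g)I-g$ is linear in $g$,
reverses products, and equals $g^{-1}$ when $\det g=1$.

\subsection{From equivariant maps to automorphisms}

\begin{definition}
Let $\Gamma$ be the group of equivariant morphisms $\SL_2(\C)^2\to\SL_2(\C)$
under pointwise multiplication. For $g\in\Gamma$ and $r\geq3$, let $\tau_g$ be
the automorphism of $X_r$ induced by
\[
(A_1,\ldots,A_r)\mapsto(A_1,\,A_2,\,g(A_1,A_2)A_3,\,A_4,\ldots,A_r).
\]
\end{definition}

By Lemma~\ref{lem:pingpong}, the words in $A,B$ form a copy of $F_2$ in
$\Gamma$. We have $\tau_g\tau_h=\tau_{gh}$ and
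\begin{equation}\label{eq:trace}
\tau_g^*t_{a_3}=\tr\bigl(g(A_1,A_2)A_3\bigr).
\end{equation}
Since $\SL_2(\C)$ spans $M_2(\C)$, this function determines $g$. Thus
$g\mapsto\tau_g$ is an injective homomorphism. It commutes with the action of
$\Aut(\C)$ on coefficients.

The next proof uses a degree count for trace polynomials of the kind found
in~\cite{Horowitz72}.

\begin{lemma}\label{lem:standard}
The automorphism $\tau_g$ is standard if and only if $g\in\pm F_2$.
\end{lemma}

\begin{proof}
If $g\in\pm F_2$, then $\tau_g$ is clearly standard. Conversely, suppose that
$\tau_g$ is standard. Then \eqref{eq:trace} equals $\pm t_w$ for some word $w$.
Setting $A_4=\cdots=A_r=I$, we may assume that $w\in F_3$. Since
\eqref{eq:trace} depends on $A_3$, we may conjugate $w$ to the form
\[
w=a_3^{m_1}u_1\cdots a_3^{m_k}u_k,\qquad k\geq1,\quad m_j\neq0,\quad u_j\in F_2,
\]
where all the $u_j$ are nontrivial if $k\geq2$.

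Take for $(A_1,A_2)$ a general conjugate of $(A_0,B_0)$. Each nontrivial $u_j$
then becomes a general conjugate of a non-scalar matrix, so all four of its
entries are nonzero. Take $A_3=\operatorname{diag}(s,s^{-1})$, and put
$m=\sum|m_j|$. Let $i_j=1$ if $m_j>0$ and $i_j=2$ if $m_j<0$, with
$i_{k+1}=i_1$. The coefficient of $s^m$ in $t_w$ is
\[
\prod_{j=1}^k(u_j)_{i_j\,i_{j+1}}\neq0.
\]
This also holds when $k=1$ and $u_1$ is trivial. But \eqref{eq:trace} has degree
at most one in $s$. Hence $m=1$, so $w=a_3^{\pm1}u_1$ and
$t_w=\tr(u_1^{\pm1}A_3)$. It follows that $g$ or $-g$ equals $u_1^{\pm1}$.
\end{proof}

\subsection{An example over the Gaussian integers}

The following calculation shows the mechanism behind all our constructions.
By the Cayley--Hamilton theorem,
\[
A^2=-I+xA,\qquad (A-iI)(A^{-1}-iI)=-ixI.
\]
Therefore
\[
(A-iI)\,BA^2B^{-1}\,(A-iI)^{-1}=-I+i(A-iI)\,BAB^{-1}\,(A^{-1}-iI).
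\]
The left hand side has determinant one and the right hand side has no poles,
so this is an element $g$ of $\Gamma$. If $g$ were unchanged on replacing $i$ by
$-i$, then $BA^2B^{-1}$ would commute with $(A+iI)^{-1}(A-iI)$, and so with $A$.
This is false. Hence $g\notin\pm F_2$, and $\tau_g$ is exotic.

The device of conjugating by a map with denominators, which then cancel because
of a congruence, is familiar from Nagata's automorphism of $\C^3$
\cite{Nagata}.

\section{Exotic automorphisms: integer coefficients}

To work over $\Z$, we replace the hypersurface $x=0$ by one on which a subgroup
of $F_2$ becomes reducible.

\subsection{The construction}\label{subs:construction}

Put $U=A$ and $V=BAB^{-1}$. These freely generate a subgroup $H$ of $F_2$.
Let $\Lambda\subset D$ be the ring of $\Z$-linear combinations of elements of
$H$, and put
\[
J=UV-VU,\qquad \delta=-\det J.
\]
A direct calculation gives
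\begin{equation}\label{eq:J}
V_0=\begin{pmatrix}-15&4\\-64&17\end{pmatrix},\qquad
J_0=\begin{pmatrix}-256&128\\0&256\end{pmatrix}.
\end{equation}
In particular, $\delta\neq0$. The matrices $J$, $JU$ and $JV$ have trace zero.
Taking adjugates, we obtain J{\o}rgensen's identities~\cite{Jorgensen}:
\begin{equation}\label{eq:jorgensen}
J^2=\delta I,\qquad JU=U^{-1}J,\qquad JV=V^{-1}J.
\end{equation}

\begin{lemma}\label{lem:double}
If $h_1,h_2\in[H,H]$, then $[h_1,h_2]\in I+\delta\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:jorgensen}, $J\Lambda=\Lambda J$ is a two-sided ideal whose square
is $\delta\Lambda$. The images of $U$ and $V$ in $\Lambda/J\Lambda$ commute, so
$h_1-I$ and $h_2-I$ lie in $J\Lambda$. Now use the identity
\begin{equation}\label{eq:commutator}
[h_1,h_2]-I=\bigl((h_1-I)(h_2-I)-(h_2-I)(h_1-I)\bigr)h_1^{-1}h_2^{-1}.
\end{equation}
\end{proof}

Let $W=[[U,V],[U^{-1},V]]$, a nontrivial element of $H$. By the lemma,
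$W=I+\delta M$ with $M\in\Lambda$. Define
\begin{equation}\label{eq:g}
h=B^2WB^{-2},\qquad g=JhJ^{-1}=I+JB^2MB^{-2}J.
\end{equation}
Then $g\in\Gamma$, and $g$ is a $\Z$-linear combination of words. So is
$g^{-1}=\bar g$. Expanding products, we find that $\tau_g^*t_w$ and
$(\tau_g^{-1})^*t_w$ are $\Z$-linear combinations of trace functions for every
$w\in F_r$. Thus $\tau_g^*\Phi_r=\Phi_r$.

\subsection{Proof that the powers are exotic}\label{subs:nonword}

\begin{proposition}\label{prop:nonword}
For $g$ as in \eqref{eq:g} and $k\neq0$, we have $g^k\notin\pm F_2$.
\end{proposition}

\begin{proof}
Write $W^k$ as an alternating product of nonzero powers $U^i=A^i$ and
$V^j=BA^jB^{-1}$. No cancellation occurs, so the reduced word
$h^k=B^2W^kB^{-2}$ begins with $B^l$, where $l$ is $2$ or $3$, followed by a
nonzero power of $A$. By Lemma~\ref{lem:pingpong},
\[
h_0^k(1)\in B_0^l(\Omega_A)\subset\{|z|\leq3/23\}.
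\]
This holds for all $k\neq0$, so the fixed points of $h_0$ lie in the same disc.

By \eqref{eq:J}, $J_0$ acts as $z\mapsto\frac12-z$. Hence $g_0=J_0h_0J_0^{-1}$
has a fixed point $z$ with $|z-\frac12|\leq\frac3{23}<\frac16$. This point lies
outside $\Omega_A\cup\Omega_B$ and is fixed by $g_0^k$. By
Lemma~\ref{lem:pingpong}, neither $g^k$ nor $-g^k$ is a nontrivial word.
Finally, $g_0^k$ is conjugate to $h_0^k$ and so is not scalar.
\end{proof}

Together with Lemma~\ref{lem:standard}, this proves Theorem~\ref{thm:integer}
with $\tau=\tau_g$.

\section{Exotic automorphisms: the Galois action}\label{sec:galois}

\subsection{Congruence subgroups}\label{subs:congruence}

\begin{definition}
For a nonzero polynomial $f\in\C[x]$, let $\Gamma(f)$ be the normal subgroup of
$\Gamma$ consisting of those $g$ for which every entry of $g-I$ is divisible by
$f(\tr A)$ in $\C[\SL_2\times\SL_2]$. A number $\alpha\in\C$ is
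\emph{attainable} if $\Gamma(x-\alpha)$ is nontrivial.
\end{definition}

The trace has nonzero differential at every non-scalar point of $\SL_2(\C)$, so
the hypersurface $x=\alpha$ is reduced. Thus $g\in\Gamma(x-\alpha)$ if and only
if $g(A,B)=I$ whenever $\tr A=\alpha$. The only scalar elements of $\Gamma$ are
$\pm I$, and $-I\notin\Gamma(f)$ if $f$ is nonconstant.

\begin{lemma}\label{lem:conjugates}
If $h,u\in D$ are not scalar, then there is $w\in F_2$ such that $whw^{-1}$ does
not commute with $u$.
\end{lemma}

\begin{proof}
Since $D$ is a quaternion division algebra, the centraliser of $u$ is the
quadratic field $K(u)$. If every $whw^{-1}$ lies in this field, then each of
them generates it, and so $F_2$ normalises it. The field has only two
$K$-automorphisms. Hence $A^2$ and $B^2$ centralise $u$, lie in $K(u)$, and
commute. This contradicts Lemma~\ref{lem:pingpong}.
\end{proof}

\begin{lemma}\label{lem:deep}
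If all roots of $f$ are attainable, then $\Gamma(f)$ contains an element that
does not commute with $A$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:conjugates} and normality, it suffices to find a non-scalar
element. We use induction on $\deg f$. If $f$ is constant, take $B$. Otherwise
write $f=(x-\alpha)f_1$, and choose non-scalar elements $h_1\in\Gamma(f_1)$ and
$h_2\in\Gamma(x-\alpha)$. After conjugating $h_2$, we may assume that they do
not commute. By \eqref{eq:commutator}, $[h_1,h_2]$ is then a nontrivial element
of $\Gamma(f)$, and so it is not scalar.
\end{proof}

Let $\mu\in\C(\lambda)$ be a nonconstant rational function satisfying
\begin{equation}\label{eq:mu}
\mu(\lambda)\,\mu(1/\lambda)=1.
\end{equation}
Note that $\mu$ has no zero or pole at $\pm1$. The eigenvalues of $\mu(A)\in D$
are $\mu(\lambda)^{\pm1}$, where $\lambda^{\pm1}$ are those of $A$. So $\mu(A)$
has determinant one and is not scalar. In particular, it generates the field
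$K(A)$.

\begin{proposition}\label{prop:step}
Suppose that $s+1/s$ is attainable for every pole $s\in\C^*$ of $\mu$.
Let $\lambda_0\in\C^*$ satisfy $\mu(\lambda_0)\in\{1,-1\}$. If
$\lambda_0=\pm1$, suppose also that $\mu'(\lambda_0)=0$.
Then $\lambda_0+1/\lambda_0$ is attainable.
\end{proposition}

\begin{proof}
For $s\in\C^*$ we have
\begin{equation}\label{eq:inverse}
(A-sI)^{-1}=\frac{A^{-1}-sI}{s\,(s+1/s-x)}.
\end{equation}
Let $f=\prod(x-s-1/s)$, the product being over the poles of $\mu$ in $\C^*$ with
multiplicity. Then $N=f(x)\mu(A)$ is regular on $\SL_2(\C)^2$, and
$\mu(A)^{-1}=\bar N/f(x)$. By Lemma~\ref{lem:deep}, there is $h\in\Gamma(f^2)$
that does not commute with $A$. The map
\[
\mu(A)\,h\,\mu(A)^{-1}=I+N\,\frac{h-I}{f(x)^2}\,\bar N
\]
is regular, so $g=[\mu(A),h]$ belongs to $\Gamma$. Since $\mu(A)$ generates
$K(A)$, we have $g\neq I$.

Now evaluate at a pair $(A,B)$ with $\tr A=\lambda_0+1/\lambda_0$. By
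\eqref{eq:mu}, $\mu$ takes the same value, $1$ or $-1$, at both eigenvalues of
$A$. If the eigenvalues coincide, then $\mu'$ vanishes there. In either case
$\mu(A)$ is defined and scalar, so $g(A,B)=I$.
\end{proof}

\subsection{Saturated subsets of the Riemann sphere}\label{subs:saturated}

To iterate Proposition~\ref{prop:step}, we use the change of variable
\[
\lambda=c(z)=\frac{1+z}{1-z}.
\]
It sends $1,-1,0,\infty$ to $\infty,0,1,-1$ respectively, and $c(-z)=1/c(z)$.
So $\mu=c\circ\nu\circ c^{-1}$ satisfies \eqref{eq:mu} exactly when $\nu$ is odd.

\begin{definition}
A set $\Sigma\subset\pone$ is \emph{saturated} if it contains $\pm1$, and if
every nonconstant odd rational function $\nu$ with
$\nu^{-1}(\{\pm1\})\subset\Sigma$ also satisfies $\nu^{-1}(0)\subset\Sigma$.
\end{definition}

\begin{proposition}\label{prop:saturated}
Every saturated set contains $\pone(\Qbar)$.
\end{proposition}

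\begin{proof}
An intersection of saturated sets is saturated, so there is a smallest one,
which we call $\Sigma$. Put $\F=\Sigma\cap\C$. We will show that $\F$ is an
algebraically closed subfield of $\C$. Call $\nu$ \emph{admissible} if it is a
nonconstant odd rational function with $\nu^{-1}(\{\pm1\})\subset\Sigma$.

\emph{Step 1: if $\nu$ is admissible, then $\nu^{-1}(\Sigma)\subset\Sigma$.}
The set $\Sigma'=\{y:\nu^{-1}(y)\subset\Sigma\}$ contains $\pm1$. Let $\eta$ be
nonconstant and odd, with $\eta^{-1}(\{\pm1\})\subset\Sigma'$. Then
$\eta\circ\nu$ is admissible, so its zeros lie in $\Sigma$. This means that
$\eta^{-1}(0)\subset\Sigma'$. Hence $\Sigma'$ is saturated and contains
$\Sigma$.

\emph{Step 2: multiplication.} The functions $z$, $-z$ and $1/z$ are admissible.
So $\Sigma$ contains $0$ and $\infty$, and is closed under negation and
inversion. For nonzero $s\in\F$, the function $z/s$ is therefore admissible, and
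Step~1 gives $s\F\subset\F$. Thus $\F\setminus\{0\}$ is a multiplicative group
containing $-1$.

\emph{Step 3: even and odd parts.} Let $P=E+O$ be a polynomial whose even part
$E$ and odd part $O$ are both nonzero, and whose roots all lie in $\F$.
We claim that
\begin{equation}\label{eq:parts}
\text{for every $b\in\F$, all roots of $O-bE$ lie in $\F$.}
\end{equation}
The function $\nu=O/E$ is odd and nonconstant. A finite solution of
$\nu(z)=\pm1$ is a root of $P(z)P(-z)$, so $\nu$ is admissible. A root of $O-bE$
either is a common root of $E$ and $O$, and hence a root of $P$, or lies in
$\nu^{-1}(b)$. The claim follows from Step~1.

\emph{Step 4: addition.} For $s\in\F$, apply \eqref{eq:parts} with $b=0$ to
\[
(z+1)^2(z+s)=z^3+(2+s)z^2+(1+2s)z+s.
\]
We find $y\in\F$ with $-y^2=1+2s$, and so $1+2s\in\F$. Taking $s=1$ and then
$s=-3$ shows that $3,5\in\F$. The polynomial
\[
(z+1)^3(z+5)=z^4+8z^3+18z^2+16z+5
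\]
has odd part $8z(z^2+2)$, so in the same way $2\in\F$. Hence
$1+s=1+2(s/2)\in\F$ for all $s\in\F$. With Step~2, this shows that $\F$ is a
field.

\emph{Step 5: induction on the degree.} Suppose that some polynomial in $\F[z]$
does not split over $\F$, and choose one, $f$, of least degree $d\geq2$. After a
translation by an element of $\F$, we may assume that the coefficient of
$z^{d-1}$ is nonzero. Then the even and odd parts $E,O$ of $f$ are nonzero.
Choose $y\in\F$ with $E(y)O(y)\neq0$, and put
\[
P(z)=O(y)E(z)-E(y)O(z).
\]
This polynomial lies in $\F[z]$, has degree $d$, and vanishes at $y$. By the
minimality of $d$, it splits over $\F$. Apply \eqref{eq:parts} to $P$ with
$b=E(y)/O(y)$. It shows that
\[
-E(y)O(z)-b\,O(y)E(z)=-E(y)f(z)
\]
splits over $\F$, a contradiction.
\end{proof}

\subsection{Proof of faithfulness}\label{subs:galois}

\begin{proposition}\label{prop:attainable}
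Every algebraic number is attainable.
\end{proposition}

\begin{proof}
Let $S$ consist of $0$, $\infty$, $\pm1$ and all $\lambda\in\C^*$ for which
$\lambda+1/\lambda$ is attainable. We check that $c^{-1}(S)$ is saturated.
It contains $\pm1$. Suppose that $\nu$ is nonconstant and odd, with
$\nu^{-1}(\{\pm1\})\subset c^{-1}(S)$. Then the poles of
$\mu=c\circ\nu\circ c^{-1}$ lie in $S\setminus\{\pm1\}$.
Proposition~\ref{prop:step} gives $\mu^{-1}(1)\subset S$, that is,
$\nu^{-1}(0)\subset c^{-1}(S)$.

By Proposition~\ref{prop:saturated}, every algebraic number other than $\pm2$ is
attainable. For the remaining two values take $\nu(z)=z^3$. The corresponding
$\mu$ has algebraic poles different from $\pm1$, and satisfies
$\mu(\pm1)=\pm1$ and $\mu'(\pm1)=0$. So Proposition~\ref{prop:step} applies once
more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:belyi}]
If $\alpha$ is algebraic, take $\tau_g$ for a nontrivial $g\in\Gamma(x-\alpha)$.

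Conversely, suppose that $\phi\neq\mathrm{id}$ fixes $\{t_{a_1}=\alpha\}$
pointwise. For some $w$, the function $\phi^*t_w-t_w$ on $R_{r,2}$ is nonzero.
It vanishes on $\{\tr A_1=\alpha\}$. It has algebraic coefficients by
Theorem~\ref{thm:integral}, whose proof below is independent of this section.
So it also vanishes on $\{\tr A_1=\sigma(\alpha)\}$ for every
$\sigma\in\Aut(\C/\Qbar)$. A nonzero regular function vanishes on only finitely
many hypersurfaces. Hence $\alpha$ has a finite orbit and is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Let $\sigma\in\Aut(\C)$ and $s\in\Qbar$ satisfy $\sigma(s)\neq s$. It suffices
to find an element of $\Gamma$ that is moved by $\sigma$. By
Proposition~\ref{prop:attainable} and Lemma~\ref{lem:deep}, there is
$h\in\Gamma(x-s-1/s)$ that does not commute with $A$. By \eqref{eq:inverse},
\[
g=(A-sI)\,h\,(A-sI)^{-1}
\]
lies in $\Gamma$. If $\sigma$ fixed both $g$ and $h$, then $h$ would commute with
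\[
(A-\sigma(s)I)^{-1}(A-sI)=I+(\sigma(s)-s)(A-\sigma(s)I)^{-1},
\]
and hence with $A$. This is a contradiction.
\end{proof}

\section{All automorphisms: integrality and countability}

We return to the notation of Section~\ref{subs:generic}, for arbitrary
$r,n\geq2$ with $(r,n)\neq(2,2)$.

\subsection{Gauss norms}\label{subs:gauss}

The ring $\Z[\SL_n]$ has a $\Z$-basis consisting of the monomials in the matrix
entries that are not divisible by the product of the diagonal entries. Taking
products gives a monomial basis $(e_j)$ of $\Z[\SL_n^r]$, which is also a
$\C$-basis of $\C[R]$.

Fix a non-archimedean absolute value $|\cdot|$ on the field $\C$. Its residue
field $\kappa$ is algebraically closed. Define the \emph{Gauss norm} on $\C[R]$
by
\[
\Bigl|\sum c_je_j\Bigr|=\max_j|c_j|.
\]
It is multiplicative because $\kappa[\SL_n^r]$ is a domain, so it extends to an
absolute value on $L$. Let $\widehat K\subset\widehat L$ be the completions of
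$K$ and $L$.

\begin{lemma}\label{lem:gauss}
The algebra $D\otimes_K\widehat K$ is a division algebra.
\end{lemma}

\begin{proof}
For $g\in M_n(\widehat L)$, let $\|g\|$ be the largest absolute value of an
entry. We claim that
\begin{equation}\label{eq:norm}
|\det g|=\|g\|^n\qquad\text{for all }g\in D.
\end{equation}
Multiplying a nonzero $g$ by an element of $K^*$, we may assume that it is
regular on $R$ and that $\|g\|=1$. Its reduction is then a nonzero equivariant
morphism $\SL_n(\kappa)^r\to M_n(\kappa)$. By Lemma~\ref{lem:division}, the
reduction of $\det g$ is nonzero. So $|\det g|=1$, as claimed.

Since $D\otimes_KL=M_n(L)$, the algebra $D\otimes_K\widehat K$ embeds in
$M_n(\widehat L)$, and $D$ is dense in it. By continuity, \eqref{eq:norm} holds
on $D\otimes_K\widehat K$. Every nonzero element therefore has nonzero reduced
norm and is invertible.
\end{proof}

\subsection{The action on the Brauer class}\label{subs:brauer}

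We use two classical results. The first is purity \cite[Section~6]{Grothendieck}:
removing a closed subset of codimension at least two from a smooth complex
variety does not change its Brauer group. The second is Amitsur's
theorem~\cite{Amitsur}: if $K_1$ is the function field of the Severi--Brauer
variety of $D$, then the kernel of $\Br(K)\to\Br(K_1)$ is generated by $[D]$.

Let $\phi\in\Aut(X)$, and let $D'$ be the central simple $K$-algebra obtained
from $D$ by extending scalars along $\phi^*\colon K\to K$.

\begin{lemma}\label{lem:brauer}
The classes $[D]$ and $[D']$ generate the same subgroup of $\Br(K)$.
\end{lemma}

\begin{proof}
The representations preserving some $k$-dimensional subspace, $0<k<n$, have
codimension at least $(r-1)k(n-k)$ in $R$. Our assumption on $(r,n)$ therefore
implies that $R^{\rm red}$ has codimension at least two.

The same is true of $Z=(\phi\circ\pi)^{-1}(X^{\rm red})$. Otherwise some
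component of $Z$ is an invariant hypersurface, with equation $f\circ\pi=0$ for a
nonconstant $f\in\C[X]$. Since $\pi$ is surjective, the zeros of
$f\circ\phi^{-1}$ lie in $X^{\rm red}$. Then the nonconstant function
$f\circ\phi^{-1}\circ\pi$ defines a nonempty hypersurface inside $R^{\rm red}$,
which is impossible.

As $\SL_n(\C)$ is $2$-connected, $H^2(R,\Z/m)=0$ for all $m\geq1$. The Kummer
sequence gives $\Br(R)=0$, and purity gives $\Br(R\setminus Z)=0$. The Azumaya
algebra $(\phi\circ\pi)^*\mathcal D$ on $R\setminus Z$ has generic fibre
$D'\otimes_KL$. Hence $L$ splits $D'$.

Now $L$ is the function field of the $\PGL_n$-torsor over $K$ associated with
$D$. Over $K_1$ this torsor is trivial, so its function field $L_1$ is purely
transcendental over $K_1$. Thus $\Br(K_1)\to\Br(L_1)$ is injective. Since
$L_1\supset L$ splits $D'$, so does $K_1$. By Amitsur's theorem, $[D']$ is a
multiple of $[D]$. The two classes have the same finite order, because $\phi^*$
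induces an automorphism of $\Br(K)$. The lemma follows.
\end{proof}

\subsection{Proof of integrality}\label{subs:traces}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
Fix an absolute value as in Section~\ref{subs:gauss}. By
Lemma~\ref{lem:brauer}, the class of $D\otimes_K\widehat K$ is a multiple of that
of $D'\otimes_K\widehat K$. The index of a multiple of a Brauer class divides the
index of the class. So Lemma~\ref{lem:gauss} shows that $D'\otimes_K\widehat K$
has index $n$, that is, it is a division algebra.

A word $w$ defines an element of $D$ with reduced norm $1$ and reduced trace
$t_w$. Its image in $D'$ has reduced norm $1$ and reduced trace $\phi^*t_w$.
Since $D'\otimes_K\widehat K$ is a division algebra, the reduced characteristic
polynomial of this image is a power of an irreducible polynomial over the
complete field $\widehat K$. Its roots therefore all have the same absolute
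value. Their product is $1$, so they have absolute value $1$, and
$|\phi^*t_w|\leq1$.

Write $\phi^*t_w=\sum c_je_j$. We have shown that $|c_j|\leq1$ for every
non-archimedean absolute value on $\C$. If $b\in\C$ is not an algebraic integer,
then $\Q(b)$ has a non-archimedean absolute value with $|b|>1$: a $p$-adic one
if $b$ is algebraic, and the one given by degree in $b$ otherwise. Any such
absolute value extends to $\C$. Hence all the $c_j$ are algebraic integers.

Finally, $\phi$ is determined by finitely many of the functions $\phi^*t_w$, so
$\Aut(X)$ is countable.
\end{proof}

\appendix

\section{Index of notation}

\begin{center}
\begin{tabular}{rl}
$R_{r,n}$, $X_{r,n}$ & representation and character varieties of $F_r$\\
$X_r$ & the character variety $X_{r,2}$\\
$t_w$, $\Phi_r$ & trace functions, and the ring they generate over $\Z$\\
$K$, $L$ & function fields of $X_{r,n}$ and $R_{r,n}$\\
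$D$ & algebra of equivariant rational maps to $M_n(\C)$\\
$A$, $B$, $x$ & two generic elements of $\SL_2$, and $\tr A$\\
$\bar g$, $g_0$ & adjugate of $g$, and value of $g$ at $(A_0,B_0)$\\
$\Omega_A$, $\Omega_B$ & the sets of Lemma~\ref{lem:pingpong}\\
$\Gamma$ & equivariant morphisms $\SL_2\times\SL_2\to\SL_2$\\
$\Gamma(f)$ & elements of $\Gamma$ congruent to $I$ modulo $f(x)$\\
$\tau_g$ & automorphism of $X_r$ attached to $g\in\Gamma$\\
$c$ & the map $z\mapsto(1+z)/(1-z)$\\
\end{tabular}
\end{center}

\end{document}
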